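\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\supp}{\operatorname{supp}}

\title{Restricted quantum unique ergodicity on compact arithmetic surfaces}
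\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the compact hyperbolic surface attached to a maximal order in an indefinite quaternion division algebra over $\QQ$. We prove unconditionally that for every $\eps>0$ there is $\delta>0$ such that all but $O(Y^\eps)$ of the normalized Hecke--Maass forms $u$ with spectral parameter $T\le Y$ satisfy
\[
\int_\cC\psi\,|u|^2\dd s=\frac{1+\kappa_\cC(u)}{\vol(X)}\int_\cC\psi\dd s+O_{\cC,\psi,\eps}(T^{-\delta})
\]
for every closed geodesic $\cC$ and every smooth $\psi$. Here $\kappa_\cC(u)\in[-1,1]$ is a normalized Hecke eigenvalue. The main step is a power saving for the mass travelling nearly parallel to $\cC$. It comes from combining amplification with growth of product sets in $\mathrm{PSL}_2(\RR)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $B\subset M_2(\RR)$ be an indefinite quaternion division algebra over $\QQ$, let $\cO$ be a maximal order, and let $\Gamma\subset G=\mathrm{PSL}_2(\RR)$ be the image of its group of units of norm one. Put
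\[
X=\Gamma\backslash\HH,\qquad \dd\mu=y^{-2}\dd x\dd y,\qquad \Delta=-y^2(\partial_x^2+\partial_y^2).
\]
The surface $X$ is compact. From an orthonormal basis of real-valued Hecke--Maass forms we keep the set $\cB$ of those $u$ with
\begin{equation}\label{eq:u}
\Delta u=\left(\frac14+T^2\right)u,\qquad \int_X|u|^2\dd\mu=1,\qquad T\ge6.
\end{equation}
By Weyl's law, $\asymp Y^2$ of them have $T\le Y$.

Lindenstrauss \cite{Lin} proved quantum unique ergodicity (QUE) for these forms: $|u|^2\dd\mu$ tends to $\dd\mu/\vol(X)$. Restricted QUE asks whether the mass also equidistributes along a single geodesic. Young \cite{You} conjectured this for even forms on the imaginary axis of the modular surface. Sun and Zhang \cite{SZ} proved his conjecture under the generalized Lindel\"of hypothesis (GLH), with error $O(T^{-1/4+\eps})$. They also report that Humphries, in a 2024 lecture, treated closed geodesics under GLH. Without GLH there are results for subsequences of density one, on the imaginary axis \cite{SZv} and on curves satisfying an asymmetry condition \cite{TZ,DZ}. Christianson, Toth and Zelditch \cite{CTZ} showed that QUE passes to the Cauchy data on a curve, but their formula gives weight zero to the directions tangent to the curve.

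On a compact surface there is no Fourier expansion at a cusp, and the tangent directions already obstruct the determination of the size of the restriction. Reznikov \cite{Rez} conjectured that the $L^2$ norm of $u$ on a closed geodesic is $O(T^\eps)$. The local bound is $O(T^{1/4})$ \cite{BGT,Rez}, which Marshall \cite{Mar} lowered to $O(T^{3/14+\eps})$ by amplification; see also \cite{HH}. We prove an asymptotic formula with a power saving, outside a very thin set of forms.

To state it, let $\cC$ be a closed geodesic, that is, the axis of a primitive hyperbolic $\gamma_0\in\Gamma$ modulo $\langle\gamma_0\rangle$. The field $K=\QQ(\gamma_0)\subset B$ is real quadratic, and a nonzero $\sigma\in K$ of trace zero acts on $\HH$ as the reflection in the axis. The group $\Gamma'=\Gamma\cap\sigma\Gamma\sigma^{-1}$ comes from the Eichler order $\cO\cap\sigma\cO\sigma^{-1}$, so it has finite index in $\Gamma$. Define
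\begin{equation}\label{eq:kappa}
\kappa_\cC(u)=\frac1{[\Gamma:\Gamma']}\int_{\Gamma'\backslash\HH}u(z)\,u(\sigma z)\dd\mu(z).
\end{equation}
This is the eigenvalue of $u$ under averaging over the correspondence $\Gamma\sigma\Gamma$. We call $\cC$ a \emph{mirror} if $\Gamma'=\Gamma$. In that case $\kappa_\cC(u)=\pm1$ is the parity of $u$ across $\cC$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are $\delta>0$ and a set $\cE\subset\cB$, with $O_\eps(Y^\eps)$ members of spectral parameter at most $Y$, such that
\begin{equation}\label{eq:main}
\int_\cC\psi\,|u|^2\dd s=\frac{1+\kappa_\cC(u)}{\vol(X)}\int_\cC\psi\dd s+O_{\cC,\psi,\eps}(T^{-\delta})
\end{equation}
for every $u\in\cB\setminus\cE$, every closed geodesic $\cC$ and every $\psi\in C^\infty(\cC)$.
\end{theorem}

For an even form on a mirror the constant is $2/\vol(X)$, the counterpart of Young's $6/\pi$. Neither $\cE$ nor $\delta$ depends on $\cC$.

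We do not remove the exceptional set, so restricted QUE for the full sequence of forms remains open. The members of $\cE$ are the forms for which certain $L$-functions $L(s,\Ad u\times\pi')$ have a zero close to $\Re s=1$. A common zero-free strip for these $L$-functions, however narrow, would give \eqref{eq:main} for every form.

The theorem also determines the size of the restriction norm, with no factor $T^\eps$.

\begin{corollary}\label{cor:arc}
Let $\mathcal J$ be a fixed arc of a closed geodesic $\cC$. As $T\to\infty$ in $\cB\setminus\cE$,
\[
\int_{\mathcal J}|u|^2\dd s=\frac{1+\kappa_\cC(u)}{\vol(X)}\operatorname{length}(\mathcal J)+o(1).
\]
Hence $\|u\|_{L^2(\mathcal J)}\ll1$, and $\|u\|_{L^2(\mathcal J)}\asymp1$ for large $T$ if $\cC$ is not a mirror.
\end{corollary}

\paragraph{\textbf{Outline of proof.}}
Zero density estimates give effective QUE outside $\cE$, as in \cite{BTZ,HT}. This evaluates the mass in a narrow strip about $\cC$. For the Fourier modes that cross $\cC$ transversally, the mass in the strip determines the mass on $\cC$.

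A mode of frequency $\tau$ with $T-|\tau|\asymp T\theta^2$ meets $\cC$ at an angle of size $\theta$. To discard these modes, we need their mass in the tube of radius $\theta$ to be a power of $T$ smaller than $\theta$. For $\theta$ near $T^{-1/2}$ this is a subconvexity problem, solved by Michel and Venkatesh \cite{MV}. For larger $\theta$ we use the amplification method of Iwaniec and Sarnak \cite{IS}, with a long amplifier like that in Marshall's conditional theorem \cite{Mar}. If the amplifier has length $L$ and each Hecke return to the tube is bounded trivially, the result is
\[
L^{-1}+L\theta^2.
\]
This is never smaller than $\theta$.

The new step is to show that most returns contribute much less than the trivial bound. Their contributions are values of one positive definite function $\Phi$ on $G$. If many were large, then $\Phi$ would be large on a substantial part of a translate of an approximate group containing many quotients of returns. Iterated commutators of these quotients fill a box transverse to the geodesic flow, of area much larger than $1/T$. An orthogonality relation shows that $\Phi$ cannot be large on such a box. The passage to an approximate group follows Bourgain and Gamburd \cite{BG} (see \cite{BISG} for noncompact groups), and the use of commutators is borrowed from the Solovay--Kitaev algorithm \cite{DN}. Our returns lie within a negative power of $T$ of a torus, so the nonconcentration hypothesis of those spectral gap arguments fails. We therefore prove the required growth directly.

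\section{Preliminaries}

Implied constants may depend on $\cO$, $\cC$, $\psi$ and the fixed small parameters, and $T$ is large in terms of these. Exponents never depend on $\cC$ or $\psi$. A quantity is \emph{negligible} if it is $O_N(T^{-N})$ for every $N$.

\subsection{Hecke--Maass forms}

Let $d>1$ be the discriminant of $B$, and let $\cO(n)$ be the set of elements of $\cO$ of norm $n$. For $(n,d)=1$ put
\[
(\mathsf T_nf)(z)=n^{-1/2}\sum_{\gamma\in\cO(1)\backslash\cO(n)}f(\gamma z),\qquad \mathsf T_nu=\lambda_u(n)u.
\]
By strong approximation, $u$ lifts to a pure tensor in an automorphic representation of $B_\bA^\times/\bA^\times$. Its Jacquet--Langlands transfer $\pi_u$ has conductor $d$ and determines $u\in\cB$. Since $\pi_u$ is special at the primes dividing $d$, its adjoint lift $\Ad u$ is cuspidal on $\mathrm{GL}_3$. The analytic conductor is $C(\Ad u)\asymp T^2$. The adjoint lift determines $\pi_u$ up to a quadratic twist \cite{Ram}, and $d$ is squarefree, so $u\mapsto\Ad u$ is injective. We use the exponent $7/64$ towards the Ramanujan conjecture \cite{KS}. We also use the bounds
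\begin{equation}\label{eq:edge}
L(1,\Ad\pi)\gg_\eps C(\pi)^{-\eps},\qquad L(1+\eps,\Ad u\times\Ad u)\ll_\eps T^\eps
\end{equation}
of \cite{HL} and \cite[Theorem~2]{Li}, where $\pi$ is cuspidal on $\mathrm{GL}_2$.

Fix $0<\omega<1/10$ and put $\omega_1=10^{-9}\omega$. We call $u$ \emph{$\omega$-regular} if
\[
L(s,\Ad u\times\pi')\ne0\qquad(\Re s\ge1-\omega,\ |\Im s|\le T)
\]
whenever $\pi'$ is the trivial representation of $\mathrm{GL}_1$ or a cuspidal representation of $\mathrm{PGL}_2$ with $C(\pi')\le T^\omega$.

\begin{lemma}\label{lem:count}
There is an absolute constant $c$ such that the number of $u\in\cB$ with $T\le Y$ that are not $\omega$-regular is $O(Y^{c\omega})$.
\end{lemma}

\begin{proof}
Fix $\pi'$ on $\mathrm{GL}_1$ or $\mathrm{GL}_2$, and let $\Pi$ run over the cuspidal representations of $\mathrm{GL}_3$ with $C(\Pi)\le Q$. By Brumley, Thorner and Zaman \cite[Section~1]{BTZ}, the functions $L(s,\Pi\times\pi')$ have together $O((C(\pi')QY)^{c'\omega})$ zeros with $\Re s\ge1-\omega$ and $|\Im s|\le Y$, with $c'$ absolute. Their result is unconditional in these degrees. They also show that there are $O(Y^{5\omega})$ choices of $\pi'$ with $C(\pi')\le Y^\omega$. Take $Q\asymp Y^2$ and sum over $\pi'$.
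\end{proof}

\begin{lemma}\label{lem:regular}
Let $u$ be $\omega$-regular. For $\pi'$ cuspidal on $\mathrm{PGL}_2$ with $C(\pi')\le T^\omega$,
\begin{equation}\label{eq:subconvex}
L(\tfrac12,\Ad u\times\pi')\ll T^{1-4\omega_1}C(\pi').
\end{equation}
For fixed $\nu,\eps>0$ and $T^\nu\le L\le T$,
\begin{equation}\label{eq:amplifier}
\sum_{L\le p\le2L}|\lambda_u(p)|\gg LT^{-\eps}.
\end{equation}
\end{lemma}

\begin{proof}
The theorem of Soundararajan and Thorner \cite{ST}, in the form \cite[Lemma~3.2]{HT}, shows that in the absence of zeros with $\Re s\ge1-\omega$ and $|\Im s|\le6$,
\[
L(\tfrac12,\Ad u\times\pi')\ll\bigl(C(\Ad u)^2C(\pi')^3\bigr)^{1/4-\omega_1}|L(\tfrac32,\Ad u\times\pi')|^2.
\]
The last factor is bounded, which gives \eqref{eq:subconvex}.

Fix a nonzero smooth $W\ge0$ supported in $[1,2]$ and apply the explicit formula for $L(s,\Ad u)$. The zeros of height at most $T$ contribute $O(L^{1-\omega}\log T)$, and those of greater height contribute a negligible amount. Higher prime powers contribute $O(L^{3/4})$. Thus
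\[
\sum_p(\lambda_u(p)^2-1)W(p/L)\log p\ll L^{1-\omega}\log T,
\]
and so $\sum_{L\le p\le2L}\lambda_u(p)^2\gg L/\log L$. By \eqref{eq:edge}, $\sum_{L\le p\le2L}\lambda_u(p)^4\ll_\eps LT^\eps$. H\"older's inequality gives \eqref{eq:amplifier}.
\end{proof}

\subsection{Effective QUE for regular forms}

The even part $u^+=\frac12(u+u\circ\sigma)$ is a function on $X'=\Gamma'\backslash\HH$, and it agrees with $u$ on $\cC$.

\begin{lemma}\label{lem:QUE}
If $u$ is $\omega$-regular and $\Theta\in C^\infty(X')$, then
\[
\int_{X'}\Theta\,|u^+|^2\dd\mu=\frac{1+\kappa_\cC(u)}{2\vol(X)}\int_{X'}\Theta\dd\mu+O\bigl(T^{-\omega_1}\|(1+\Delta)^2\Theta\|_2\bigr).
\]
\end{lemma}

\begin{proof}
For constant $\Theta$ this is \eqref{eq:kappa}. The orthogonal complement of the constants has an orthonormal basis of eigenfunctions $\phi$ that lift to pure tensors. Let $t$ be the spectral parameter of $\phi$ and $\pi'$ its transfer to $\mathrm{PGL}_2$, so that $C(\pi')\asymp(1+|t|)^2$. We claim that for $u_1,u_2\in\{u,u\circ\sigma\}$,
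\begin{equation}\label{eq:triple}
\int_{X'}u_1u_2\,\phi\dd\mu\ll T^{-\omega_1}(1+|t|)^2.
\end{equation}
If $C(\pi')>T^\omega$, this follows from $\|\phi\|_\infty\ll(1+|t|)^{1/2}$.

Suppose $C(\pi')\le T^\omega$. Up to sign, $u\circ\sigma$ lifts to the translate of $u$ by the finite part of $\sigma^{-1}$, so it is a pure tensor in the same representation. Ichino's formula \cite{Ich} expresses the squared modulus of the integral in \eqref{eq:triple} as
\[
\frac{L(\frac12,\Ad u\times\pi')L(\frac12,\pi')}{L(1,\Ad u)^2L(1,\Ad\pi')}
\]
times a constant and times local integrals of products of three matrix coefficients, at infinity and at a fixed finite set of primes. At these primes the vectors have bounded level. Since $3\cdot7/64<1/2$, the local integrals there are $O(1)$ and the local $L$-factors are $\asymp1$. The integral at infinity is Watson's quotient of gamma factors \cite{Wat}, which is $O(T^{-1})$ for $|t|\le T$ by Stirling's formula. Now \eqref{eq:edge}, \eqref{eq:subconvex} and the convexity bound for $L(\frac12,\pi')$ give \eqref{eq:triple}.

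Expand $\Theta$ in the basis and apply Cauchy--Schwarz, using $\sum_\phi(1+|t|)^{-4}<\infty$.
\end{proof}

\section{Radial integrals}

Conjugate the embedding of $B$ so that $K$ consists of diagonal matrices. The axis of $\gamma_0$ is then the imaginary axis. We use the coordinates
\[
z=e^s(\tanh r+i\sech r),\qquad \dd\mu=\cosh r\dd r\dd s.
\]
The reflection $\sigma$ is $r\mapsto-r$, and $\gamma_0^{\pm1}$ is $s\mapsto s+\ell$, where $\ell$ is the length of $\cC$. With $\tau_m=2\pi m/\ell$, write
\begin{equation}\label{eq:Fourier}
u=\sum_{m\in\ZZ}u_m(r)e^{i\tau_ms},\qquad
U(s,r):=\sqrt{\cosh r}\;u^+=\sum_{m\in\ZZ}c_mE_m(r)e^{i\tau_ms}.
\end{equation}
Here $c_m=u_m(0)$, and the eigenvalue equation shows that $E_m$ is the even solution of
\[
E_m''+Q_mE_m=0,\qquad E_m(0)=1,\qquad Q_m(r)=T^2-\left(\tau_m^2+\tfrac14\right)\sech^2r.
\]
For $0<\theta\le1$ we have
\begin{equation}\label{eq:even}
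|c_m|^2\int_{-\theta}^\theta E_m^2\dd r\le\int_{-\theta}^\theta|u_m|^2\cosh r\dd r,
\end{equation}
and the sum of the right side over all $m$ is $O(1)$.

\subsection{Truncation}

Modes of frequency noticeably larger than $T$ do not reach the geodesic.

\begin{lemma}\label{lem:trunc}
Fix $\nu>0$ and let $T^{-1/2+\nu}\le\theta\le1/2$. Then
\[
\sum_{|\tau_m|\ge T(1+\theta^2)}|c_m|^2\sup_{|r|\le\theta/4}E_m(r)^2
\]
is negligible.
\end{lemma}

\begin{proof}
For these $m$ we have $-Q_m\ge T^2\theta^2/4$ on $[0,\theta]$. Hence $E_m$ is positive and increasing there. By comparison with the equation with constant coefficient, $E_m(r)\ge E_m(\theta/4)\cosh(T\theta^2/8)$ for $\theta/2\le r\le\theta$. Now sum \eqref{eq:even} over $m$.
\end{proof}

\subsection{Integral asymptotics}

Fix an even smooth $\chi\ge0$ supported in $[-1,1]$ with integral one, and put $\chi_\rho(r)=\rho^{-1}\chi(r/\rho)$.

\begin{lemma}\label{lem:WKB}
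Let $T^{-1/2}\le\theta\le1/2$ and $0<\rho\le\theta$. If $|\tau_m|,|\tau_n|\le T(1-\theta^2)$, then
\[
\int\chi_\rho E_mE_n\dd r=\frac12+O\left((1+|m-n|)\frac\rho\theta+\frac1{T\theta\rho}\right).
\]
\end{lemma}

\begin{proof}
On $[-\theta,\theta]$ we have $Q_m\gg T^2\theta^2$, $Q_m'\ll T^2|r|$ and $Q_m''\ll T^2$. The integral of $Q_m^{-1/4}|(Q_m^{-1/4})''|$ over this interval is therefore $O(1/(T\theta^2))$. The Liouville--Green approximation \cite[Chapter~6, Theorem~2.2]{Olv} gives, for $|r|\le\rho$,
\[
E_m(r)=\cos S_m(r)+O\left(\frac{\rho^2}{\theta^2}+\frac1{T\theta^2}\right),\qquad S_m(r)=\int_0^r\sqrt{Q_m}.
\]
The derivative of $\sqrt{Q_m}$ with respect to $\tau_m$ is $O(1/\theta)$, so $S_m-S_n\ll|m-n|\rho/\theta$. The derivative of $S_m+S_n$ is $\gg T\theta$ and is monotone on each side of $0$. Hence $\int\chi_\rho\cos(S_m+S_n)\dd r\ll1/(T\theta\rho)$. The product formula for cosines completes the proof.
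\end{proof}

\section{Decomposition of the restriction integral}

The mass of the nearly tangent modes in the tube of radius $\theta$ is measured by
\[
M_u(\theta)=\sum_{||\tau_m|-T|\le T\theta^2}\ \int_{-\theta}^\theta|u_m(r)|^2\cosh r\dd r.
\]
The following estimate is the main step. It is proved in Sections~\ref{sec:reduction} and~\ref{sec:returns}.

\begin{proposition}\label{prop:tube}
For every $0<\nu<1/10$ there is $0<\delta_1\le\nu$, depending only on $\nu$, such that every $\omega$-regular $u$ satisfies
\[
M_u(\theta)\ll\theta\,T^{-\delta_1}\qquad(T^{-1/2+\nu}\le\theta\le T^{-\nu}).
\]
\end{proposition}

By \cite[Theorem~1.1]{MV}, there is an absolute $0<\delta_0<1/4$ such that
\begin{equation}\label{eq:MV}
L(\tfrac12,\Pi)\ll_KC(\Pi)^{1/4-\delta_0}
\end{equation}
for all unitary cuspidal representations $\Pi$ of $\mathrm{GL}_2(\bA_K)$. For the proof of the theorem we choose
\begin{equation}\label{eq:parameters}
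\nu=\min\left(\frac{\omega_1}{20},\frac{\delta_0}2\right),\qquad\theta_0=T^{-\nu},\qquad\rho=\theta_0T^{-\delta_1/2}.
\end{equation}
We will compare the restriction integral and the strip average
\[
I_u(\psi)=\int_0^\ell\psi(s)|U(s,0)|^2\dd s,\qquad
J_u(\psi)=\int_0^\ell\!\int\psi(s)\chi_\rho(r)|U(s,r)|^2\dd r\dd s.
\]
Write $U=U_1+U_2$, where $U_1$ consists of the terms of \eqref{eq:Fourier} with $|\tau_m|\le T(1-\theta_0^2)$.

\subsection{Transversal modes}

\begin{lemma}\label{lem:transversal}
We have
\[
\int_0^\ell\!\int\psi\chi_\rho|U_1|^2\dd r\dd s=\frac12\int_0^\ell\psi|U_1(s,0)|^2\dd s+O\left(T^{-\delta_1/2}\int_0^\ell|U_1(s,0)|^2\dd s\right).
\]
\end{lemma}

\begin{proof}
Expand the square and apply Lemma~\ref{lem:WKB} with $\theta=\theta_0$. The error from the pair $(m,n)$ is $O(T^{-\delta_1/2}(1+|m-n|)|c_mc_n|)$ times the Fourier coefficient of $\psi$ of index $n-m$. These coefficients decay rapidly, so Cauchy--Schwarz gives the stated error.
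\end{proof}

\subsection{Tangential modes}

We begin with the frequencies closest to $T$.

\begin{lemma}\label{lem:top}
Every $u\in\cB$ satisfies $\sum_{||\tau_m|-T|\le T^{2\nu}}|c_m|^2\ll T^{-\nu/2}$.
\end{lemma}

\begin{proof}
Restrict the lift of $u$ to $K^\times\bA^\times\backslash\bA_K^\times$. It is invariant under a fixed open compact subgroup of the finite ideles, and the quotient by this subgroup is a finite union of circles. Hence $c_m$ is a sum of $O(1)$ toric periods, against characters $\Omega$ of bounded finite conductor and archimedean frequency $\pm\tau_m$.

Let $\pi_{u,K}$ be the base change of $\pi_u$. By Waldspurger's formula \cite{Wal}, the squared modulus of such a period is $L(\frac12,\pi_{u,K}\otimes\Omega)/L(1,\Ad u)$ times a constant and times local integrals of matrix coefficients over the torus. The factors at the fixed set of bad primes are $O(1)$, because $7/64<1/2$. At infinity the spherical function at distance $|s|$ is $O((T\sinh|s|)^{-1/2})$, so the integral is $O(T^{-1/2})$.

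In our range $C(\pi_{u,K}\otimes\Omega)\ll T^{2+4\nu}$. Thus \eqref{eq:edge} and \eqref{eq:MV} give $|c_m|^2\ll T^{\nu-2\delta_0+\eps}$. There are $O(T^{2\nu})$ terms, and $\delta_0\ge2\nu$.
\end{proof}

\begin{lemma}\label{lem:tangential}
If $u$ is $\omega$-regular, then
\[
\int_0^\ell|U_2(s,0)|^2\dd s+\int_0^\ell\!\int\chi_\rho|U_2|^2\dd r\dd s\ll T^{-\delta_1/2}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:trunc} and \eqref{eq:even}, the second integral is $O(\rho^{-1}M_u(\theta_0))$ up to a negligible error. Proposition~\ref{prop:tube} bounds this by $O(T^{-\delta_1/2})$.

In the first integral, the modes with $|\tau_m|\ge T-T^{2\nu}$ are covered by Lemma~\ref{lem:top} and by Lemma~\ref{lem:trunc} with $\theta=T^{-1/2+\nu}$. The others lie in $O(\log T)$ ranges
\[
T\theta^2/4\le T-|\tau_m|\le T\theta^2,\qquad T^{-1/2+\nu}\le\theta\le\theta_0.
\]
In such a range, apply Lemma~\ref{lem:WKB} with $m=n$, with $\theta/2$ in place of $\theta$, and with a width equal to a small constant times $\theta$. It gives $\int_{-\theta}^\theta E_m^2\dd r\gg\theta$. By \eqref{eq:even}, the range contributes $O(\theta^{-1}M_u(\theta))=O(T^{-\delta_1})$.
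\end{proof}

\section{Reduction of the tube sum}\label{sec:reduction}

Fix $\nu$, and let $\theta$ be as in Proposition~\ref{prop:tube}. We identify a real matrix of positive determinant with its image in $G$, and write
\[
a(s)=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad
n(\xi)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\qquad
\bar n(\zeta)=\begin{pmatrix}1&0\\\zeta&1\end{pmatrix},\qquad A=a(\RR).
\]
The group $G$ acts on $L^2(\HH)$ by $(gF)(z)=F(g^{-1}z)$.

We may assume $M=M_u(\theta)>0$. Choose a real $w\in C_c^\infty(\RR)$ with $\sum_{j\in\ZZ}w(s+j\ell)=1$, and define a function on $\HH$ by
\[
f=M^{-1/2}\,w(s)\,\mathbf 1_{|r|\le\theta}\sum_{|\tau_m-T|\le T\theta^2}u_m(r)e^{i\tau_ms}.
\]
Since $u$ is real, the frequencies near $T$ carry half of $M$. Therefore
\begin{equation}\label{eq:f}
\int_\HH u\bar f\dd\mu=\frac\ell2M^{1/2},\qquad\|(\partial_s-iT)^jf\|_2\ll_j(T\theta^2)^j\quad(j\ge0).
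\end{equation}

Fix an even $\Psi_0\ge0$ with $\Psi_0(0)=1$ whose Fourier transform is smooth and compactly supported. Put
\[
\Psi(t)=\Psi_0(t-T)+\Psi_0(t+T),\qquad F=\Psi\Bigl(\sqrt{\Delta-\tfrac14}\Bigr)f,\qquad\Phi(g)=\langle gF,F\rangle.
\]
By finite propagation speed, $F$ is supported in a fixed compact set. By the spectral theorem, and because $\partial_s$ commutes with $\Delta$,
\begin{equation}\label{eq:F}
\|F\|_2\ll1,\qquad\|\nabla F\|_2\ll T,\qquad\|(\partial_s-iT)F\|_2\ll T\theta^2.
\end{equation}
So $\Phi$ is bounded, is supported in a fixed compact subset of $G$, and has Lipschitz constant $O(T)$.

\subsection{The matrix coefficient}

We use the Helgason transform \cite{Hel}
\[
\widehat F(t,x)=\int_\HH F(z)P(z,x)^{1/2+it}\dd\mu(z),\qquad P(z,x)=\frac{\Im z}{|z-x|^2}\qquad(t>0,\ x\in\RR).
\]
It is an isometry for a constant multiple of the measure $t\tanh(\pi t)\dd t\dd x$, and
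\begin{equation}\label{eq:model}
\widehat{g^{-1}F}(t,x)=|g'(x)|^{1/2+it}\widehat F(t,gx),\qquad\widehat F(t,x)=\Psi(t)\widehat f(t,x).
\end{equation}

\begin{lemma}\label{lem:support}
Fix $0<\eps<\nu/2$. Outside the set $|t-T|\le T^\eps$, $|x|\le\theta T^\eps$, the $L^2$ norm of $\widehat F$ is negligible. For $g$ of determinant one, $\Phi(g)$ is negligible unless both off-diagonal entries of $g$ are $O(\theta T^\eps)$.
\end{lemma}

\begin{proof}
The restriction on $t$ comes from $\Psi$. Suppose $|t-T|\le T^\eps$ and $|x|>\theta T^\eps$, and put $v=xe^{-s}$. Then
\[
P=\frac{e^{-s}\sech r}{1-2v\tanh r+v^2},\qquad
\partial_s(Ts+t\log P)=T-t+\frac{2tv(v-\tanh r)}{1-2v\tanh r+v^2}.
\]
On the support of $f$ the last expression is $\asymp T\min(1,x^2)\ge T^{1+2\eps}\theta^2$, and its derivatives in $s$ are $O(T\min(1,x^2))$. By \eqref{eq:f}, each integration by parts in $s$ saves a factor $T^{2\eps}$. Hence $\widehat f(t,x)\ll_NT^{-N}(1+|x|)^{-1}$, which proves the first assertion.

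By \eqref{eq:model}, $\Phi(g)$ is now negligible unless $g$ maps some point of $[-\theta T^\eps,\theta T^\eps]$ into this interval. Since $\Phi$ has compact support, this bounds the upper right entry. The function $\overline{f(-1/z)}$ has the same support in $r$ and satisfies the same derivative bounds as $f$. The same argument applied to it bounds the lower left entry.
\end{proof}

Next we bound the set of large values of $\Phi$ on a slice transverse to $A$.

\begin{lemma}\label{lem:slice}
Let $g$ lie in a fixed compact set, let $k=1+O(T^{-\nu/2})$, and let $1\le V\le T^{\nu/5}$. The set of $(\xi,\zeta)\in[-1,1]^2$ such that
\[
\bigl|\Phi\bigl(gk\,n(\xi)\bar n(\zeta)a(s)\,k^{-1}\bigr)\bigr|\ge1/V\quad\text{for some }|s|\le T^{-1+\nu/4}
\]
has area $O(V^2/T)$.
\end{lemma}

\begin{proof}
The value in question is $\langle n(\xi)\bar n(\zeta)a(s)F_1,F_2\rangle$, where $F_1=k^{-1}F$ and $F_2=(gk)^{-1}F$. We make three changes, each of which alters its modulus by $O(T^{-\nu/4})=o(1/V)$.

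First, \eqref{eq:F} gives $\|(\partial_s-iT)F_1\|_2\ll T^{1-\nu/2}$, so we may replace $a(s)F_1$ by $e^{-iTs}F_1$. Second, by Lemma~\ref{lem:support} we may truncate $\widehat F_1$ to $|t-T|\le T/2$ and $|x|\ll T^{-\nu/2}$. Third, $\|\partial_x\widehat F_2\|_2\ll T$, so we may truncate the Fourier transform of $\widehat F_2$ in $x$ to frequencies $|y|\le T^{1+\nu/4}$.

Let $W_1,W_2\in L^2(\RR)$ be the truncated functions at a fixed $t$, with $G$ acting by \eqref{eq:model}. We claim that
\begin{equation}\label{eq:orth}
\int_{-1}^1\int_\RR|\langle n(\xi)\bar n(\zeta)W_1,W_2\rangle|^2\dd\xi\dd\zeta\ll T^{-1}\|W_1\|_2^2\|W_2\|_2^2.
\end{equation}
The Fourier transform of $\bar n(\zeta)W_1$ at $y$ is
\[
Z(\zeta,y)=\int W_1(x)\frac{e^{i\varphi(\zeta,x)}}{1+\zeta x}\dd x,\qquad\varphi=2t\log(1+\zeta x)-\frac{yx}{1+\zeta x}.
\]
For $|\zeta|\le2$ and $x,y$ in the truncated ranges,
\[
\partial_x\partial_\zeta\varphi=\frac{2t}{(1+\zeta x)^2}+\frac{2yx}{(1+\zeta x)^3}\asymp T,
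\]
and further derivatives in $\zeta$ are $O(T)$. Insert a smooth cutoff in $\zeta$, expand $|Z|^2$, and integrate by parts twice in $\zeta$. The resulting kernel is $O((1+T|x_1-x_2|)^{-2})$, so Schur's test gives $\int_{-1}^1|Z(\zeta,y)|^2\dd\zeta\ll T^{-1}\|W_1\|_2^2$. Since $n(\xi)$ acts by translation, Plancherel's theorem in $\xi$ now gives \eqref{eq:orth}.

Integrate over $t$ using Minkowski's inequality and Cauchy--Schwarz. The modified matrix coefficient then has squared $L^2$ norm $O(1/T)$ on $[-1,1]^2$, and Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Amplification}

The algebra $B$ is the direct sum of $K$ and its orthogonal complement, which consists of antidiagonal matrices. Hence every element of $\cO$ has the form
\begin{equation}\label{eq:gamma}
\gamma=\begin{pmatrix}\alpha&\beta\\\beta'&\alpha'\end{pmatrix},\qquad(\alpha,\alpha')\in\Lambda,\quad(\beta,\beta')\in\Lambda',
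\end{equation}
for fixed lattices $\Lambda,\Lambda'\subset\RR^2$ with $(1,1)\in\Lambda$. On $\Lambda'$ the reduced norm $-\beta\beta'$ is rational with bounded denominator. Since $B$ is a division algebra,
\begin{equation}\label{eq:norm}
|\beta\beta'|\gg1\qquad((\beta,\beta')\in\Lambda'\setminus\{0\}).
\end{equation}

For a given $L$, let $\cS(\beta,\beta')$ be the set of matrices of the form \eqref{eq:gamma} that have the given off-diagonal entries, have determinant in $[L^2,4L^2]$, and lie in $\supp\Phi$. If $|\beta\beta'|\le L^2/2$, its members satisfy $|\alpha|\asymp|\alpha'|\asymp L$, so there are $O(L^2)$ of them.

\begin{proposition}\label{prop:amplify}
If $u$ is $\omega$-regular, $T^\nu\le L\le T$ and $0<\eps<\nu/2$, then
\[
M_u(\theta)\ll\frac{T^\eps}L+\frac{T^\eps}{L^3}\sum_{\substack{(\beta,\beta')\in\Lambda'\\|\beta|,|\beta'|\le L\theta T^\eps}}\ \sum_{\gamma\in\cS(\beta,\beta')}|\Phi(\gamma)|.
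\]
\end{proposition}

\begin{proof}
Let $F_\Gamma=\sum_{\gamma\in\Gamma}\gamma F$. Then $\|F_\Gamma\|_{L^2(X)}\ll1$, and $\langle u,F_\Gamma\rangle=\Psi(T)\frac\ell2M^{1/2}$ by \eqref{eq:f}. Put $\mathsf T=\sum_{L\le p\le2L}\operatorname{sgn}(\lambda_u(p))\mathsf T_p$. This operator is self-adjoint, so \eqref{eq:amplifier} and Cauchy--Schwarz give
\[
L^2T^{-\eps}M\ll|\langle\mathsf Tu,F_\Gamma\rangle|^2\le\|\mathsf TF_\Gamma\|^2.
\]
Use the relations $\mathsf T_p\mathsf T_q=\mathsf T_{pq}+\mathbf 1_{p=q}$ and unfold. This gives
\[
\|\mathsf TF_\Gamma\|^2\ll L+\frac1L\sum_{L^2\le n\le4L^2}\ \sum_{\gamma\in\cO(n)}|\Phi(\gamma)|.
\]
Lemma~\ref{lem:support}, applied with $\eps/2$, restricts the off-diagonal entries as stated.
\end{proof}

\section{Estimation of Hecke returns}\label{sec:returns}

We show that $\Phi$ is small on almost all of $\cS(\beta,\beta')$ when $(\beta,\beta')\ne0$. We write $|E|$ for the Haar measure of $E\subset G$, and $\check f(g)=f(g^{-1})$.

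We need Tao's form of the Balog--Szemer\'edi--Gowers theorem \cite[Theorem~5.4]{Tao}. Let $V\ge2$, and let $E\subset G$ be a precompact set of positive measure with $\|\check{\mathbf 1}_E*\mathbf 1_E\|_2^2\ge|E|^3/V$. Then there are a symmetric open precompact set $\cA$ and an element $g_0\in G$ with
\begin{equation}\label{eq:BSG}
|E\cap g_0\cA|\ge V^{-O(1)}|E|,\qquad|\cA^j|\le V^{O(j)}|E|\quad(j\ge1),
\end{equation}
where the implied constants are absolute. The theorem is stated for open $E$, and the measurable case follows by outer regularity.

The first lemma transfers large values of $\Phi$ from a set to words formed from that set.

\begin{lemma}\label{lem:words}
For every $\eta>0$ and $N\ge1$ there is $\delta=\delta(\eta,N)>0$ with the following property. Suppose $|\Phi|\ge T^{-\delta}$ on a finite nonempty set $\cS_0\subset G$. Then there is $\cS_1\subset\cS_0$ with $\#\cS_1\ge T^{-\eta}\#\cS_0$ such that, for every $\cD\subset(\cS_1^{-1}\cS_1)^N$, some $g\in G$ satisfies
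\[
\#\{d\in\cD:|\Phi(gd)|\ge T^{-\eta}\}\ge T^{-\eta}\#\cD.
\]
\end{lemma}

\begin{proof}
We may assume $\eta<1$. Let $\eta'$ be a small absolute constant times $\eta/N$, and put $V=T^{\eta'}$ and $J=\lceil4/\eta'\rceil$. We construct probability densities $f_0,f_1,\dots$ on $G$ such that $|\Phi|\ge e_j$ wherever $f_j>0$. Here $e_0=T^{-\delta}/2$ and $e_{j+1}=e_j^2/C$, with $C$ a large constant.

Let $f_0$ be the average of the uniform densities on the balls of radius $T^{-2}$ about the points of $\cS_0$. It has the required property because $\Phi$ has Lipschitz constant $O(T)$. Given $f_j$, choose $c(g)$ of modulus one with $c\Phi=|\Phi|$. Cauchy--Schwarz gives
\[
e_j^2\le\left|\left\langle\int c(g)f_j(g)\,gF\dd g,\ F\right\rangle\right|^2\le\Phi(1)\int|\Phi|\,(\check f_j*f_j)\dd g.
\]
Hence $\check f_j*f_j$ has mass at least $e_{j+1}$ on the set $\{|\Phi|\ge e_{j+1}\}$. Let $f_{j+1}$ be its normalized restriction to this set, so that
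\begin{equation}\label{eq:dominate}
f_{j+1}\le e_{j+1}^{-1}\,\check f_j*f_j.
\end{equation}
Choose $\delta$ so small that $e_0e_1\cdots e_J\ge1/V$.

All the $f_j$ are supported in $\supp\Phi$, so $\|f_j\|_2\gg1$. Also $\|f_0\|_2\ll T^3$. Thus $\|f_{j+1}\|_2\ge V^{-1}\|f_j\|_2$ for some $j<J$. For this $j$, \eqref{eq:dominate} gives
\[
\|\check f_j*f_j\|_2\ge V^{-2}H^{1/2},\qquad H=\|f_j\|_2^2.
\]
Let $E=\{V^{-6}H\le f_j\le V^3H\}$. The part of $f_j$ above this range has $L^1$ norm at most $V^{-3}$, and the part below it has $L^2$ norm at most $V^{-3}H^{1/2}$. By Young's inequality, removing both parts changes $\check f_j*f_j$ by $O(V^{-3}H^{1/2})$ in $L^2$. It follows that
\[
|E|^3\ge\|\check{\mathbf 1}_E*\mathbf 1_E\|_2^2\ge V^{-O(1)}H^{-3},\qquad|E|\le V^6H^{-1}.
\]
So there are $\cA$ and $g_0$ satisfying \eqref{eq:BSG}. Put $E'=E\cap g_0\cA$. Then $|\Phi|\ge1/V$ on $E'$, and $\int_{g_0\cA}f_j\ge V^{-O(1)}$.

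Iterating \eqref{eq:dominate} in its right-hand factor shows that $f_j$ is at most $V$ times an average of left translates of $f_0$. Hence $\int_{g_1\cA}f_0\ge V^{-O(1)}$ for some $g_1\in G$. Let $\cS_1$ be the set of points of $\cS_0$ whose ball meets $g_1\cA$. Then $\#\cS_1\ge V^{-O(1)}\#\cS_0$, and each $d\in\cD$ is within $O_N(T^{-2})$ of some $d^*\in\cA^{2N}$. Since $G$ is unimodular,
\[
\int_G\#\{d\in\cD:gd^*\in E'\}\dd g=|E'|\,\#\cD.
\]
The integrand is supported in $g_0\cA^{2N+1}$, which has measure at most $V^{O(N)}|E'|$. It is therefore at least $V^{-O(N)}\#\cD$ for some $g$. When $gd^*\in E'$, the Lipschitz bound gives $|\Phi(gd)|\ge1/(2V)$. The choice of $\eta'$ completes the proof.
\end{proof}

The second lemma shows that short words in the returns fill a slice of area larger than $1/T$.

\begin{lemma}\label{lem:fill}
There is $N=N(\nu)$ such that the following holds whenever $\eta>0$ is sufficiently small in terms of $\nu$. Suppose
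\[
T^\nu\le L\le T^{(1-\nu)/2},\qquad T^{-\eta}\le|\beta|,|\beta'|\le T^\eta,
\]
and let $\cS_1\subset\cS(\beta,\beta')$ have at least $L^2T^{-2\eta}$ elements. Then there are $k=1+O(T^{-\nu/2})$, a number $r_1\le T^{-3/2}$, and a set $\cD\subset k^{-1}(\cS_1^{-1}\cS_1)^Nk$ with
\[
r_1^2\,\#\cD\ge T^{-1+\nu/100}.
\]
The elements of $\cD$ have the form $n(\xi)\bar n(\zeta)a(s)$ with $|\xi|,|\zeta|\le1/2$ and $|s|\le T^{-1+\nu/4}$, and their coordinates $(\xi,\zeta)$ are $r_1$-separated.
\end{lemma}

\begin{proof}
Put $\nu'=\nu/100$. In this proof $Y_1\lesssim Y_2$ means $|Y_1|\le T^{C\eta}Y_2$ with $C$ depending only on $\nu$, and $\approx$ means that this holds in both directions. For $g=n(\xi)\bar n(\zeta)a(s)$ write $v(g)=(\xi,\zeta)$. This is a chart on $G/A$ near the identity coset.

\emph{Step 1: an almost diagonal element.}
Only $O(L^2T^{-3\eta})$ elements of $\cS_1$ have $|\alpha-\alpha'|\le LT^{-3\eta}$, and we discard them. The diagonals of the others are covered by $O(LT^{\nu'})$ progressions with difference $(1,1)$ and length $LT^{-\nu'}$. One progression contains $\gtrsim LT^{-\nu'}$ of them. So $\cS_1$ contains two matrices $\gamma_1$ and $\gamma_2=\gamma_1+j\cdot1$ with $j\approx LT^{-\nu'}$.

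The eigenvalues $\alpha_1,\alpha_2$ of $\gamma_1$ are real and lie within $O(1)$ of its diagonal entries. In particular $|\alpha_1-\alpha_2|\approx L$, and
\[
\gamma_1=k\begin{pmatrix}\alpha_1&0\\0&\alpha_2\end{pmatrix}k^{-1},\qquad k=\begin{pmatrix}1&x\\x'&1\end{pmatrix},\qquad x,x'\lesssim L^{-1}.
\]
Therefore $k^{-1}\gamma_1^{-1}\gamma_2k=a(\pm h)$ in $G$, where
\[
e^{\pm h}=1+\frac{j(\alpha_2-\alpha_1)}{\alpha_1(\alpha_2+j)},\qquad 0<h\approx T^{-\nu'}.
\]
The set $\mathcal W=k^{-1}\cS_1^{-1}\cS_1k$ is symmetric, so it contains both $a(h)$ and $a(-h)$. It also contains the identity.

\emph{Step 2: one scale.}
For $\gamma\in\cS_1$ written as in \eqref{eq:gamma}, the coset $\gamma kA$ contains $\left(\begin{smallmatrix}1&y\\y'&1\end{smallmatrix}\right)$, where
\[
y=\frac{\alpha x+\beta}{\alpha'+\beta'x}\lesssim L^{-1},\qquad y'=\frac{\alpha'x'+\beta'}{\alpha+\beta x'}\lesssim L^{-1}.
\]
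Equivalently, $(\alpha,\alpha')$ solves the linear system
\begin{equation}\label{eq:linear}
x\alpha-y\alpha'=-\beta+\beta'xy,\qquad-y'\alpha+x'\alpha'=-\beta'+\beta x'y'.
\end{equation}
Its determinant $xx'-yy'$ satisfies
\[
xx'-yy'+\frac{\beta\beta'+\beta'x\alpha+\beta x'\alpha'}{\alpha\alpha'}\lesssim L^{-4}.
\]
Discard those $\gamma$ for which the numerator of the fraction has modulus at most $T^{-3\eta}|\beta\beta'|$. If there are any, the gradient of this affine function of $(\alpha,\alpha')$ is $\gg|\beta\beta'|/L$. They then lie in a strip of width $O(LT^{-3\eta})$, so there are $O(L^2T^{-3\eta})$ of them.

For the remaining $\gamma$ the determinant has modulus $\gtrsim L^{-2}$, so the inverse matrix of \eqref{eq:linear} has entries $\lesssim L$. Suppose that two such elements have points $(y,y')$ at distance $\lesssim h/L$. Subtracting their equations \eqref{eq:linear} shows that their diagonals differ by $\lesssim hL$. Thus a ball of radius $\lesssim h/L$ contains the point $(y,y')$ for $\lesssim(hL)^2$ elements, out of $\gtrsim L^2$ in all.

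Left multiplication by $k^{-1}\gamma_1^{-1}$ distorts distances near the identity coset by a bounded factor, and moves that coset by $\lesssim L^{-1}$. A maximal separated subset therefore gives a number $R\approx L^{-1}$ and a set $\cD_0\subset\mathcal W$ with
\[
\#\cD_0\gtrsim h^{-2},\qquad|v(d)|\le R,\qquad|v(d)-v(d')|\ge T^\eta hR\quad(d\ne d'\text{ in }\cD_0).
\]

\emph{Step 3: finer scales.}
Put $\mathfrak c(g)=a(h)ga(-h)g^{-1}$. If $v(g)=(\xi,\zeta)$ and $\zeta_1=(e^{-h}-1)\zeta$, then
\[
\mathfrak c(g)=n(e^h\xi)\,\bar n(\zeta_1)\,n(-\xi).
\]
Its lower right entry is $1-\xi\zeta_1$, and
\[
v(\mathfrak c(g))=\left((e^h-1)\xi-\frac{\xi^2\zeta_1}{1-\xi\zeta_1},\ \zeta_1(1-\xi\zeta_1)\right).
\]
As a function of $v(g)$ in the disc of radius $R$, this map fixes $0$ and has derivative $h(\operatorname{diag}(1,-1)+o(1))$.

For $1\le i\le4/\nu'$ put $\cD_i=\mathfrak c^i(\cD_0)$. This set has $\#\cD_0$ elements, each a word of length $O_\nu(1)$ in $\mathcal W$. They lie within $O(h^iR)$ of the identity, their lower right entries are $1+O((h^iR)^2/h)$, and their coordinates $v$ are separated by $\gg T^\eta h^{i+1}R$.

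Let $i_0$ be least with $r_0:=h^{i_0}R\le T^{-1/2+3\nu'}$, and let $i_1$ be greatest with $r_1:=h^{i_1+1}R\ge T^{-2}$. Since $R\gtrsim T^{-1/2+\nu/2}$, we have
\[
1\le i_0<i_1\le4/\nu',\qquad r_0\ge T^{-1/2+\nu'},\qquad r_1\le T^{-3/2}.
\]
Define $\cD=\cD_{i_0}\cD_{i_0+1}\cdots\cD_{i_1}$. Then $\cD\subset\mathcal W^N$ with $N$ depending only on $\nu$.

Suppose that two sequences of factors first differ at the index $i$. The later factors change $v$ by $O(h^{i+1}R)$, and the common earlier factors distort distances by a bounded factor. So the two products have coordinates $v$ at distance $\gg T^\eta h^{i+1}R$, which exceeds $r_1$. In particular the products are distinct, and
\[
\#\cD\gtrsim h^{-2(i_1-i_0+1)}=(r_0/r_1)^2.
\]
Hence $r_1^2\#\cD\gtrsim T^{-1+2\nu'}$, which gives the required bound when $\eta$ is small.

Finally, each product has off-diagonal entries $O(r_0)$ and lower right entry $1+O(r_0^2/h)$. That entry equals $e^{-s/2}$, so $|s|\le T^{-1+8\nu'}\le T^{-1+\nu/4}$.
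\end{proof}

The two lemmas are incompatible with Lemma~\ref{lem:slice} unless large values are rare.

\begin{proposition}\label{prop:returns}
There is $0<\delta_2\le\nu$, depending only on $\nu$, such that
\[
\sum_{\gamma\in\cS(\beta,\beta')}|\Phi(\gamma)|\ll L^2T^{-\delta_2}
\]
whenever $T^\nu\le L\le T^{(1-\nu)/2}$ and $T^{-\delta_2}\le|\beta|,|\beta'|\le T^{\delta_2}$.
\end{proposition}

\begin{proof}
Take $N$ and $\eta\le\nu/300$ as in Lemma~\ref{lem:fill}, and put $\delta_2=\min(\eta,\delta(\eta,N))$. Let $\cS_0$ be the set of $\gamma\in\cS(\beta,\beta')$ with $|\Phi(\gamma)|\ge T^{-\delta_2}$. These matrices have distinct images in $G$, since $\beta\ne0$ is fixed. It suffices to show that $\#\cS_0<L^2T^{-\delta_2}$.

Suppose otherwise. Take $\cS_1$ from Lemma~\ref{lem:words}, and then $k$, $r_1$ and $\cD$ from Lemma~\ref{lem:fill}. Applying Lemma~\ref{lem:words} to $k\cD k^{-1}$, we find $g$ with $|\Phi(gkdk^{-1})|\ge T^{-\eta}$ for at least $T^{-\eta}\#\cD$ elements $d\in\cD$. Since $\Phi$ has compact support, $g$ lies in a fixed compact set.

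Moving $v(d)$ by less than $r_1/2$ changes the value of $\Phi$ by $O(T^{-1/2})$, and the discs of this radius about the points $v(d)$ are disjoint. So the set in Lemma~\ref{lem:slice}, with $V=2T^\eta$, has area
\[
\gg T^{-\eta}r_1^2\,\#\cD\ge T^{-1+\nu/100-\eta}.
\]
That lemma bounds the same area by $O(T^{-1+2\eta})$. Since we are free to take $\eta<\nu/300$, this is a contradiction for large $T$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tube}]
Apply Proposition~\ref{prop:amplify} with $L=\theta^{-1}T^{\delta_2/4}$ and $\eps=\delta_2/20$. Then $T^\nu\le L\le T^{(1-\nu)/2}$. The pair $(\beta,\beta')=(0,0)$ contributes $O(L^2)$ to the double sum.

There are $O(T^{3\delta_2/5})$ other pairs. Each has $|\beta|,|\beta'|\le T^{3\delta_2/10}$, and hence $|\beta|,|\beta'|\ge T^{-\delta_2}$ by \eqref{eq:norm}. By Proposition~\ref{prop:returns}, their total contribution is also $O(L^2)$. Therefore
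\[
M_u(\theta)\ll T^\eps/L=\theta\,T^{-\delta_2/5},
\]
and we may take $\delta_1=\delta_2/5$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:arc}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\omega$ with $c\omega\le\eps$, where $c$ is as in Lemma~\ref{lem:count}. Let $\cE$ be the set of forms that are not $\omega$-regular. By that lemma it has the required size. Let $u\notin\cE$, and choose the parameters by \eqref{eq:parameters}.

Let $\Theta$ be the sum of the translates of $\psi(s)\chi_\rho(r)$ over $\langle\gamma_0\rangle\backslash\Gamma'$. At each point only $O(1)$ terms are nonzero, so $\|(1+\Delta)^2\Theta\|_2\ll\rho^{-5}\le T^{\omega_1/2}$. Unfolding in Lemma~\ref{lem:QUE} gives
\begin{equation}\label{eq:strip}
J_u(\psi)=\frac{1+\kappa_\cC(u)}{2\vol(X)}\int_0^\ell\psi\dd s+O(\rho^2+T^{-\omega_1/2}).
\end{equation}
In particular $\int_0^\ell\int\chi_\rho|U_1|^2\dd r\dd s\le J_u(1)\ll1$. Lemma~\ref{lem:transversal} with $\psi=1$ then shows that $\int_0^\ell|U_1(s,0)|^2\dd s\ll1$.

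By these bounds, Lemma~\ref{lem:tangential} and Cauchy--Schwarz, replacing $U$ by $U_1$ changes each of $I_u(\psi)$ and $J_u(\psi)$ by $O(T^{-\delta_1/4})$. Lemma~\ref{lem:transversal} therefore gives
\[
I_u(\psi)=2J_u(\psi)+O(T^{-\delta_1/4}).
\]
With \eqref{eq:strip}, this proves \eqref{eq:main} for $\delta=\delta_1/4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arc}]
Choose smooth functions $\psi_-\le\mathbf 1_{\mathcal J}\le\psi_+$ whose integrals are arbitrarily close, and apply the theorem to each. Since $|\kappa_\cC(u)|\le1$, this gives the asymptotic formula and the upper bound.

Up to sign, $\kappa_\cC(u)$ is the product over $p\nmid d$ of the zonal spherical functions of $\pi_{u,p}$ evaluated at $\sigma$. Each factor has modulus at most one. If $\cC$ is not a mirror, then $\sigma\notin\QQ_p^\times\cO_p^\times$ for some such $p$. By the exponent $7/64$, the factor at this prime has modulus at most a constant less than one, independent of $u$. Hence $1+\kappa_\cC(u)\gg1$, and the lower bound follows.
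\end{proof}

\end{document}
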